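\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\fl}{\operatorname{fl}}

\begin{document}

\title[Random Polytopes in a Polytope]{On Random Polytopes in a Polytope, Flags, and Polynomials in $\log n$}
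\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the R\'enyi-Sulanke formula for random polygons in a polygon to all dimensions and all cumulants. Let $P_n$ be the convex hull of $n$ uniform random points in an arbitrary $d$-dimensional polytope $P$. We prove that every joint cumulant of the face numbers and the rescaled missed volume of $P_n$ is a polynomial in $\log n$ of degree at most $d-1$, up to an error $O(n^{-c})$. For general polytopes of dimension at least three only the leading terms of the expectations were known. The first coefficient of the polynomial is a universal multiple of the number of flags of $P$. The second involves one further affine invariant, the same for every cumulant, which we express through edge lengths and dihedral angles. For the expected number of vertices we evaluate both coefficients explicitly.
\end{abstract}

\maketitle

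\section{Introduction}

The asymptotic theory of random polytopes begins with a formula of R\'enyi and Sulanke \cite{RS} for the expected number of vertices of a random polygon in a polygon. Their formula is complete, in that its error term tends to zero. In higher dimensions the known formulas for a general polytope stop after the leading term, which exceeds the unknown remainder only by about a factor of $\log n$. In this paper we obtain the complete formula in every dimension. We do so for all face numbers and for the volume, and for variances and higher cumulants as well as for expectations.

We first recall what is known, and then describe the results and their proofs.

\subsection*{Random polytopes in a polytope}
Let $P\subset\R^d$, $d\geqslant2$, be a convex polytope of volume $1$. Let $P_n$ be the convex hull of $n$ independent uniform points in $P$, and let $\Pi_t$ be the convex hull of a Poisson process of intensity $t$ in $P$. We write $f_k$ for the number of $k$-dimensional faces. If $P$ is a polygon with $m$ vertices, then by \cite{RS}
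\begin{equation}\label{eq-RS}
\E f_0(P_n)=\frac{2m}{3}(\log n+\gamma)+\frac23\sum_{i=1}^m\log T_i+o(1),
\end{equation}
where $\gamma$ is Euler's constant and the $T_i$ are the areas of the triangles spanned by three consecutive vertices. The leading term of the variance was found by Groeneboom \cite{Gro}, and its constant term by Gusakova, Reitzner and Th\"ale \cite{GRT}.

A \emph{flag} of $P$ is a chain of faces $\Phi=(F_0\subset\dots\subset F_d=P)$ with $\dim F_j=j$. Let $\fl(P)$ be the number of flags. B\'ar\'any and Buchta \cite{BB} proved that
\begin{equation}\label{eq-BB}
\E f_0(P_n)=\frac{\fl(P)}{(d+1)^{d-1}(d-1)!}\log^{d-1}n+O(\log^{d-2}n\,\log\log n).
\end{equation}
Simple polytopes had been treated by Affentranger and Wieacker \cite{AW}, and Reitzner \cite{Re05} obtained the leading term of every $\E f_k(P_n)$. For $\Pi_t$, the order of the variances was determined by B\'ar\'any and Reitzner \cite{BRa,BRb}, and their leading terms were found by Calka and Yukich \cite{CY} when $P$ is simple. Apart from special cases, notably the exact formula for the tetrahedron \cite{BuR}, we know of no result that identifies a second term when $d\geqslant3$. For smooth convex bodies, in contrast, full asymptotic expansions of the expected volume have long been available \cite{Gru,Re04}.

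\subsection*{Main results}
Along with $f_0,\dots,f_{d-1}$ we consider the rescaled missed volume
\[
f_*(P_n)=n\vol(P\setminus P_n),\qquad f_*(\Pi_t)=t\vol(P\setminus\Pi_t).
\]
Fix $r\geqslant1$ and $\bk=(k_1,\dots,k_r)\in\{0,\dots,d-1,*\}^r$, and let $\kappa_\bk$ denote the joint cumulant of $f_{k_1},\dots,f_{k_r}$. Thus $r=1$ gives the expectations and $r=2$ the variances and covariances. Our first result is the following (see Theorem \ref{th-poly}, which also gives an integral formula for every coefficient).

\begin{theorem*}[Polynomiality]
There are a polynomial $Q_{P,\bk}$ of degree at most $d-1$ and a constant $c>0$ such that both $\kappa_\bk(P_n)$ and $\kappa_\bk(\Pi_n)$ are equal to
\[
Q_{P,\bk}(\log n)+O(n^{-c}).
\]
\end{theorem*}

Next we describe how the top of the polynomial depends on $P$. For a flag $\Phi$ and $2\leqslant j\leqslant d$, let $\vartheta_j(\Phi)$ be the dihedral angle of the $j$-dimensional polytope $F_j$ at its face $F_{j-2}$, and let $|F_1|$ be the length of the edge $F_1$. For a polytope of any volume put
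\begin{equation}\label{eq-Lambda}
\Lambda(P)=\sum_\Phi\log\Biggl(\frac{|F_1|^d}{\vol(P)}\prod_{j=2}^d\bigl(\sin\vartheta_j(\Phi)\bigr)^{d+1-j}\Biggr).
\end{equation}
The individual terms depend on the Euclidean structure, but we will see that their sum is an affine invariant. If $P$ is simple, and $\Delta_v$ is the volume of the parallelepiped spanned by the edges at the vertex $v$, then (cf. Example \ref{ex-simple})
\begin{equation}\label{eq-simple}
\Lambda(P)=d!\sum_v\log\frac{\Delta_v}{\vol(P)}.
\end{equation}

\begin{theorem*}[Second coefficient]
There are constants $a_\bk$ and $b_\bk$, depending only on $d$ and $\bk$, such that for every $P$
\[
Q_{P,\bk}(L)=a_\bk\fl(P)\,L^{d-1}+\bigl((d-1)a_\bk\Lambda(P)+b_\bk\fl(P)\bigr)L^{d-2}+\text{terms of lower degree}.
\]
\end{theorem*}

This is Theorem \ref{th-second}. In general $a_\bk$ and $b_\bk$ are given by convergent multiple integrals, which we do not evaluate. We do compute them for the expected number of vertices (cf. Theorem \ref{th-vertices}). Let $p_k(q)=1+q+\dots+q^k$, and put
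\begin{equation}\label{eq-gamma}
E_d=\int_0^1\frac{p_d^{\,d-1}\bigl(d\,p_d\,p_d''-(d-1)(p_d')^2\bigr)}{(d+1)\,p_{d-1}^{\,d+2}}\,dq,
\qquad
\gamma_d=\gamma+dE_d-\log d!-\sum_{j=2}^{d+1}\frac1j.
\end{equation}

\begin{theorem*}[R\'enyi-Sulanke formula in dimension $d$]
There is a polynomial $R_P$ of degree at most $d-3$, equal to zero if $d=2$, such that
\[
\E f_0(P_n)=\frac{\fl(P)\log^{d-1}n+(d-1)\bigl(\Lambda(P)+\gamma_d\fl(P)\bigr)\log^{d-2}n}{(d+1)^{d-1}(d-1)!}+R_P(\log n)+O(n^{-c}).
\]
\end{theorem*}

By Efron's identity \cite{Ef} the same formula holds for $\E f_*(P_n)$. We have not tried to optimize the exponent $c$.

The proofs go as follows. We write the cumulant as the integral over $P$ of an affinely invariant density, and show that the integrals defining this density converge exponentially fast in the Thompson metric, even when $P$ is replaced by an unbounded polyhedron (Theorem \ref{th-decay}). We then parametrize each simplex of the barycentric subdivision of $P$ by a cube $[0,1]^d$. After an affine rescaling, the polytope $P$ seen from the point with parameter $y$ becomes a polyhedron $K_y$. This family extends to the closed cube, whether or not $P$ is simple, and the density is H\"older continuous there (Lemma \ref{lem-holder}). An alternating sum over the coordinate faces of the cube then splits the integral into pieces, each of which is a polynomial in $\log t$ up to a power of $1/t$ (Lemma \ref{lem-trunc}). The first two coefficients come from the vertex $y=0$ and the edges through it. There $K_y$ is an orthant or the product of an orthant and a segment, which accounts for the universality.

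\subsection*{The planar case}
For $d=2$ we have $E_2=\int_0^1(1+q+q^2)(1+q)^{-4}dq=5/12$, so that $\gamma_2=\gamma-\log2$. A polygon of area $1$ has $\fl(P)=2m$ and $\Lambda(P)=2\sum_i\log(2T_i)$, and we recover \eqref{eq-RS}. The second theorem explains why the same sum $\sum_i\log T_i$ appears in the variance formula of \cite{GRT}, and shows that it governs all higher cumulants too.

\subsection*{Examples in dimension three}
For $d=3$ the integrand in \eqref{eq-gamma} is $p_3^2(1+4q+q^2)/p_2^5$, and
\[
E_3=\frac7{12}+\frac{2\pi}{27\sqrt3},\qquad \gamma_3=\gamma+\frac23-\log6+\frac{2\pi}{9\sqrt3}.
\]
A tetrahedron has $\fl=24$ and $\Lambda=24\log6$. Hence in this case
\[
\E f_0(P_n)=\frac34\log^2n+\Bigl(1+\frac{3\gamma}2+\frac{\pi}{3\sqrt3}\Bigr)\log n+\text{constant}+O(n^{-c}).
\]
The cube and the regular octahedron both have $48$ flags, so \eqref{eq-BB} does not tell them apart. Their invariants $\Lambda$ are $0$ and $48\log(3/2)$. A random polytope in the octahedron therefore has, on average, $3\log(3/2)\log n+O(1)$ more vertices than one in the cube.

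\subsection*{Relation with earlier work}
The planar argument of \cite{GRT} cuts the boundary into convex chains, and its authors point out that it does not extend to higher dimensions. The argument of \cite{CY} uses a logarithmic scaling transform at each simple vertex. The case of general polytopes is left open in \cite[Section 1, Remark (vi)]{CY}, and it is contained in the leading term of our second theorem. The constant $a_\bk$ of each variance is positive, by the result of \cite{CY} for the cube.

Several of our tools are borrowed. Macbeath regions entered the subject with B\'ar\'any and Larman \cite{BL}, and are used to control dependence in \cite{BRa,CY}. Bounding cumulants through the approximate factorization of distant clusters is a standard method; see \cite{BY} for its use in geometric probability. The decomposition of $P$ according to its flags goes back to \cite{BB}. The alternating sums in Lemma \ref{lem-trunc} are those of Arthur's truncation \cite{Ar}, in the combinatorial form given by Asgari and Kaveh \cite{AK}; we need only the case of an orthant and prove it directly. Finally, a second coefficient given by a different sum of logarithms over flags was found by Faifman, Vernicos and Walsh \cite{FVW} for the volume of balls in Funk geometry.

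\section{Preliminaries}

The letters $C$ and $c$ denote positive constants whose values may change from line to line. In this section and the next they depend only on $d$, $\bk$ and the number $m$ of inequalities below. Afterwards they may also depend on $P$.

\subsection{Macbeath regions and the Thompson metric}\label{subsec-macbeath}
Let
\[
K=\{z\in\R^d:\ell_i(z)\geqslant0,\ i=1,\dots,m\}
\]
be a polyhedron which contains no line and has non-empty interior $K^\circ$. The $\ell_i$ are affine functions that are positive on $K^\circ$; redundant and constant ones are allowed. Let $\mu$ be $t$ times Lebesgue measure on $K$, where $t>0$. For $x,z\in K^\circ$ and $v\in\R^d$ put
\[
\|v\|_x=\max_i\frac{|\ell_i(x+v)-\ell_i(x)|}{\ell_i(x)},\qquad
\delta(x,z)=\max_i\Bigl|\log\frac{\ell_i(z)}{\ell_i(x)}\Bigr|.
\]
The first is a norm, and the second is the Thompson metric. Let $W(x,\rho)=\{x+v:\|v\|_x\leqslant\rho\}$. Then $W(x,1)=K\cap(2x-K)$ is the \emph{Macbeath region} of $x$. We define
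\[
\lambda(x)=\mu(W(x,1)),\qquad d\sigma=\lambda^{-1}d\mu.
\]

If $W$ is a convex body symmetric about $x$, and $\ell$ is affine with $\ell(x)=1$, then
\begin{equation}\label{eq-slab}
\vol\{z\in W:|\ell(z)|\leqslant\varepsilon\}\leqslant4\varepsilon\vol(W)\qquad(\varepsilon>0).
\end{equation}
Indeed, we may assume that $\varepsilon\leqslant1/2$ and that $\ell$ is not constant. By Brunn's theorem the volume of the section $W\cap\{\ell=h\}$ is non-decreasing for $h\leqslant1$, and it suffices to compare the ranges $[-\varepsilon,\varepsilon]$ and $[1/2,1]$ of $h$.

\begin{lemma}\label{lem-geom}
Let $x,z\in K^\circ$.
\begin{itemize}
\item[(a)] $\|\cdot\|_x\leqslant e^{\delta(x,z)}\|\cdot\|_z$ and $\lambda(z)\leqslant e^{d\delta(x,z)}\lambda(x)$.
\item[(b)] A $\delta$-ball of radius $R$ has $\sigma$-measure at most $C(1+R)^m$.
\item[(c)] Let $\rho\geqslant1$ and $R>\log(1+\rho)$, and let $Z$ be the set of points of $K^\circ\cap W(x,\rho)$ at $\delta$-distance at least $R$ from $x$. Then $\mu(Z)$, and $\lambda(z)$ for every $z\in Z$, are at most $C\rho^de^{-R}\lambda(x)$.
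\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is immediate from the definitions. For (b), divide the ball around $x$ into at most $(4R+2)^m$ classes according to the integers $\lfloor2\log(\ell_i(z)/\ell_i(x))\rfloor$. The class of $z$ lies in $W(z,1)$, because $e^{1/2}-1<1$, and $\lambda\geqslant e^{-d/2}\lambda(z)$ on it. So its $\sigma$-measure is at most $e^{d/2}$.

For (c), let $z\in Z$. Since $\ell_i(z)\leqslant(1+\rho)\ell_i(x)$ for all $i$, there is an $i$ with $\ell_i(z)\leqslant e^{-R}\ell_i(x)$. The bound for $\mu(Z)$ follows from \eqref{eq-slab}. Moreover $W(z,1)\subset W(x,3\rho)$, and $0\leqslant\ell_i\leqslant2e^{-R}\ell_i(x)$ on $W(z,1)$. Thus \eqref{eq-slab} also bounds $\lambda(z)$.
\end{proof}

\subsection{Cumulants}\label{subsec-cumulants}
Let $\cC$ be a non-empty finite set, and let $p_J$, $J\subseteq\cC$, be numbers with $p_\emptyset=1$. Put
\begin{equation}\label{eq-cumulant}
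\kappa[p]=\sum_{\cJ}(-1)^{|\cJ|-1}(|\cJ|-1)!\prod_{J\in\cJ}p_J,
\end{equation}
where $\cJ$ runs over the partitions of $\cC$. The joint cumulant of random variables $Y_j$, $j\in\cC$, is the case $p_J=\E\prod_{j\in J}Y_j$. The number $\kappa[p]$ is the coefficient of $\prod_{j\in\cC}\zeta_j$ in $\log\sum_Jp_J\prod_{j\in J}\zeta_j$. Consequently $\kappa[p]=0$ if $\cC$ is the disjoint union of non-empty sets $\cC'$ and $\cC''$ such that $p_J=p_{J\cap\cC'}\,p_{J\cap\cC''}$ for all $J$.

\section{Convergence}

In this section we define a density for the cumulant $\kappa_\bk$ and prove that it makes sense on every polyhedron $K$ as in Section \ref{subsec-macbeath}. Let $\eta$ be a Poisson process with intensity measure $\mu$.

For $E,\omega\subset\R^d$ let $\chi(E,\omega)=1$ if there is a closed half-space whose boundary contains $E$ and whose interior misses $\omega$, and let $\chi(E,\omega)=0$ otherwise. This function is non-increasing in both arguments. If $K=P$, then $\eta$ is almost surely finite and in general position, so that
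\begin{equation}\label{eq-scores}
f_k(\Pi_t)=\sum_{E\subset\eta,\ |E|=k+1}\chi(E,\eta),\qquad f_*(\Pi_t)=\int\chi(\{x\},\eta)\,d\mu(x).
\end{equation}
(A polytope of dimension less than $d$ is counted as a face of itself.)

\begin{lemma}\label{lem-local}
Let $x\in K^\circ$, $\rho\geqslant1$ and $W=W(x,\rho)$.
\begin{itemize}
\item[(a)] $\E\chi(\{x\},\eta)\leqslant Ce^{-c\lambda(x)}$.
\item[(b)] There is an event $\Omega(x,\rho)$, of probability at least $1-C\rho^{2d}e^{-c\rho\lambda(x)}$, on which the following holds. Whenever $x\in E\subset K$ and $\eta\cap W\subset\omega\subset K$, we have $\chi(E,\omega)=\chi(E,\omega\cap W)$, and both sides vanish unless $E\subset W$.
\end{itemize}
\end{lemma}

\begin{proof}
By John's theorem there are affine coordinates in which $x=0$ and $B\subset W(x,1)\subset\sqrt d\,B$, where $B$ is the Euclidean unit ball. In these coordinates $\mu$ has density at least $c\lambda(x)$. Every open half-space with $0$ on its boundary contains one of the $2^d$ open orthants of $B$. This proves (a).

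By a \emph{tube} we mean a set $[a,b]+\frac1{10}B$ contained in $K\cap\rho B$, where $a,b\in(10d)^{-1}\Z^d$ and $|a-b|\geqslant\rho/4$. There are at most $C\rho^{2d}$ tubes, each of $\mu$-measure at least $c\rho\lambda(x)$. Let $\Omega(x,\rho)$ be the event that $\eta$ meets all of them.

Assume this event, and let $H$ be a closed half-space whose boundary contains $E$ and whose interior misses $\omega\cap W$. Both assertions of (b) follow once we show that $K\cap H\subset W$. If this fails, then $K\cap H$ contains a point $z$ with $|z|=\rho$. By convexity $K\supset[0,z/2]+\frac12B$. Let $\nu$ be the inward unit normal of $H$. The set
\[
[0,z/2]+\tfrac14\nu+\tfrac15B
\]
lies in $K\cap\rho B$ and in the interior of $H$. Moving the end points of its axis to the nearest grid points, we see that it contains a tube, and hence a point of $\eta\cap W$. This is a contradiction.
\end{proof}

A \emph{pattern} $A$ consists of an integer $N$ and subsets $A_1,\dots,A_r$ covering $\{1,\dots,N\}$, subject to the following conditions: $|A_j|=k_j+1$ if $k_j\neq*$, and $A_j$ is a singleton disjoint from the other $A_i$ if $k_j=*$. There are finitely many patterns. For $x_1,\dots,x_N\in K^\circ$ and $J\subseteq\{1,\dots,r\}$ put
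\[
X_j=\{x_i:i\in A_j\},\qquad S_J=\bigcup_{j\in J,\ k_j\neq*}X_j,\qquad
p_J=\E\prod_{j\in J}\chi(X_j,\eta\cup S_J).
\]
Join $i$ and $j$ if $A_i\cap A_j\neq\emptyset$, and let $\cC$ be the set of connected components of the resulting graph on $\{1,\dots,r\}$. We identify a subset of $\cC$ with its union, and let $u_A(x_1,\dots,x_N)=\kappa[p]$ be the sum \eqref{eq-cumulant} over the partitions of $\cC$.

\begin{definition}[Cumulant density]\label{def-g}
For $x\in K^\circ$ we set
\[
g(K,x,t)=\sum_A\frac1{N!}\int u_A(x,x_2,\dots,x_N)\,d\mu(x_2)\cdots d\mu(x_N).
\]
\end{definition}

Absolute convergence is proved in Corollary \ref{cor-conv}. The definition does not involve the $\ell_i$, and for every affine bijection $\alpha$ of $\R^d$ we have
\begin{equation}\label{eq-invariance}
g(\alpha K,\alpha x,t)=g(K,x,t\,|\det\alpha|).
\end{equation}

\begin{lemma}\label{lem-density}
We have $\kappa_\bk(\Pi_t)=t\int_Pg(P,x,t)\,dx$.
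\end{lemma}

\begin{proof}
Multiply out the expressions \eqref{eq-scores}, and number the points that occur in all possible ways. The multivariate Mecke formula \cite[Theorem 4.4]{LP} gives
\[
\E\prod_{j=1}^rf_{k_j}(\Pi_t)=\sum_A\frac1{N!}\int p_{\{1,\dots,r\}}\,d\mu^N.
\]
Apply this to each block $J$ of a partition $\cJ$ of $\{1,\dots,r\}$, and multiply the results. If the block $J$ uses $N_J$ points and $N=\sum N_J$, then the labels $1,\dots,N$ can be distributed among the blocks in $N!/\prod N_J!$ ways. So the product is the sum of $\frac1{N!}\int\prod_{J\in\cJ}p_J\,d\mu^N$ over those patterns for which every block of $\cJ$ is a union of components. Now sum over $\cJ$ as in \eqref{eq-cumulant}.
\end{proof}

\begin{theorem}[Exponential decay]\label{th-decay}
Let $D=\max_{i,j}\delta(x_i,x_j)$ and $M=\max_i|\log\lambda(x_i)|$. Then
\[
|u_A(x_1,\dots,x_N)|\prod_{i=1}^N\lambda(x_i)\leqslant Ce^{-c(D+M)}.
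\]
\end{theorem}

\begin{proof}
For each $i$, every product in the sum $u_A$ has a factor bounded by $\E\chi(\{x_i\},\eta)$, and the other factors lie in $[0,1]$. By Lemma \ref{lem-local}(a) we get $|u_A|\leqslant C\prod_ie^{-c\lambda(x_i)}$. Hence the left hand side is at most $Ce^{-M}$.

Put $R=D/(2N)$ and $\varepsilon=1/(8dN)$. The bound just obtained suffices if $R$ is bounded or if $M\geqslant\varepsilon R$. So assume that $R$ is large and $M<\varepsilon R$. Then $\prod\lambda(x_i)\leqslant e^{R/8}$, and it is enough to prove that
\begin{equation}\label{eq-cluster}
|u_A|\leqslant Ce^{-R/4}.
\end{equation}

Since $D>2R(N-1)$, the points $x_i$ can be divided into two non-empty groups at $\delta$-distance more than $2R$ from each other. The open $R$-neighborhoods $U'$ and $U''$ of the two groups are disjoint. Let $\rho=e^{R/(2d)}$, so that $\rho^de^{-R}=e^{-R/2}$. If $x_i$ and $x_j$ lie in different groups, then
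\begin{equation}\label{eq-apart}
x_j\notin W(x_i,\rho).
\end{equation}
Otherwise Lemma \ref{lem-geom}(c) would give $e^{-2\varepsilon R}\leqslant\lambda(x_j)/\lambda(x_i)\leqslant Ce^{-R/2}$, which is false for large $R$.

Let $\Omega$ be the event that, for every $i$, the event $\Omega(x_i,\rho)$ occurs and all points of $\eta\cap W(x_i,\rho)$ are at $\delta$-distance less than $R$ from $x_i$. We have $\rho\lambda(x_i)\geqslant e^{R/(4d)}$ and $\lambda(x_i)\leqslant e^{R/4}$. By Lemmas \ref{lem-local}(b) and \ref{lem-geom}(c), the probability that $\Omega$ fails is $O(e^{-R/4})$.

Suppose first that some $X_j$ meets both groups. By \eqref{eq-apart} and Lemma \ref{lem-local}(b), $\chi(X_j,\eta)=0$ on $\Omega$. Then $p_J=O(e^{-R/4})$ whenever $j\in J$, and \eqref{eq-cluster} follows.

Otherwise the two groups divide $\cC$ into non-empty sets $\cC'$ and $\cC''$. Let $J\subseteq\cC$, and write $J'=J\cap\cC'$ and $J''=J\cap\cC''$. Let $j\in J'$ and $x\in X_j$. On $\Omega$, the sets $\eta\cup S_J$ and $(\eta\cap U')\cup S_{J'}$ have the same intersection with $W(x,\rho)$, by \eqref{eq-apart}. So Lemma \ref{lem-local}(b) gives
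\[
\chi(X_j,\eta\cup S_J)=\chi\bigl(X_j,(\eta\cap U')\cup S_{J'}\bigr).
\]
The same holds for $J''$ and $U''$. Since $\eta\cap U'$ and $\eta\cap U''$ are independent, applying this to $J$, $J'$ and $J''$ yields $p_J=p_{J'}p_{J''}+O(e^{-R/4})$. The vanishing property in Section \ref{subsec-cumulants} now gives \eqref{eq-cluster}.
\end{proof}

\begin{corollary}[Absolute convergence]\label{cor-conv}
Let $R\geqslant0$. The integral of $\lambda(x)|u_A(x,x_2,\dots,x_N)|$ with respect to $\mu^{N-1}$, over the set where $D\geqslant R$, is at most $Ce^{-cR-c|\log\lambda(x)|}$. In particular $g$ is well defined, and $\lambda(x)|g(K,x,t)|\leqslant Ce^{-c|\log\lambda(x)|}$.
\end{corollary}

\begin{proof}
Write $d\mu=\lambda\,d\sigma$, and combine Theorem \ref{th-decay} with Lemma \ref{lem-geom}(b).
\end{proof}

\section{Polynomiality}

We now analyze the integral in Lemma \ref{lem-density} on each simplex of the barycentric subdivision of $P$. Throughout we write $w_j=d+1-j$ and $w=(w_1,\dots,w_d)$.

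\subsection{Rescaling along a flag}
Fix a flag $\Phi$, and let $o_j$ be the centroid of $F_j$. Let $h_j=h_j(\Phi)$ be the distance from $o_j$ to $\aff F_{j-1}$, and put $D_\Phi=h_1\cdots h_d$. For $y\in(0,1]^d$ define an affine map by
\[
\alpha_y(z)=o_0+\sum_{j=1}^dy_1\cdots y_j\,z_j\,(o_j-o_{j-1}).
\]
Then $|\det\alpha_y|=D_\Phi\prod_jy_j^{w_j}$. Let $\one=(1,\dots,1)$. Up to a null set, $x=\alpha_y(\one)$ parametrizes the simplex $\conv(o_0,\dots,o_d)$, and
\begin{equation}\label{eq-jacobian}
dx=|\det\alpha_y|\prod_j\frac{dy_j}{y_j}.
\end{equation}

Let $\ell\geqslant0$ be a facet inequality of $P$. Its \emph{index} is the least $p$ with $\ell(o_p)>0$. Then $\ell(o_j)>0$ for all $j\geqslant p$. With the conventions $z_0=1$ and $\ell(o_{-1})=0$ we have
\begin{equation}\label{eq-facet}
\frac{\ell(\alpha_y(z))}{y_1\cdots y_p}=\sum_{j=p}^dy_{p+1}\cdots y_j\,\bigl(\ell(o_j)-\ell(o_{j-1})\bigr)z_j.
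\end{equation}
The right hand side is a polynomial in $y$. For every $y\in[0,1]^d$ its value at $z=\one$ is a convex combination of $\ell(o_p),\dots,\ell(o_d)$, and so is positive. Dividing by this value, we obtain an affine function $\ell_y$ with $\ell_y(\one)=1$ whose coefficients are Lipschitz on $[0,1]^d$. Let
\[
K_y=\{z:\ell_y(z)\geqslant0\text{ for all facet inequalities }\ell\text{ of }P\},\qquad y\in[0,1]^d.
\]
Thus $K_y=\alpha_y^{-1}P$ for $y\in(0,1]^d$.

Every $p\in\{1,\dots,d\}$ occurs as an index, since some facet contains $F_{p-1}$ but not $F_p$. Choosing one facet for each $p$ gives, by \eqref{eq-facet}, a triangular system of linear forms with non-zero diagonal. So no $K_y$ contains a line. By compactness, the norms $\|\cdot\|_\one$ of the $K_y$ are uniformly equivalent to the Euclidean norm. We define
\[
G_\Phi(y,s)=e^s\,g(K_y,\one,e^s),\qquad y\in[0,1]^d,\ s\in\R.
\]
Substituting $y_j=e^{-\xi_j}$, we obtain from Lemma \ref{lem-density}, \eqref{eq-invariance} and \eqref{eq-jacobian} the exact formula
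\begin{equation}\label{eq-exact}
\kappa_\bk(\Pi_t)=\sum_\Phi J_\Phi(\log t+\log D_\Phi),\qquad
J_\Phi(T)=\int_{\R_+^d}G_\Phi\bigl(e^{-\xi},T-\langle w,\xi\rangle\bigr)\,d\xi.
\end{equation}

\begin{lemma}\label{lem-holder}
For all $y,y'\in[0,1]^d$ and $s\in\R$,
\[
|G_\Phi(y,s)|\leqslant Ce^{-c|s|},\qquad |G_\Phi(y,s)-G_\Phi(y',s)|\leqslant C|y-y'|^ce^{-c|s|}.
\]
\end{lemma}

\begin{proof}
In $K_y$ with intensity $e^s$ we have $ce^s\leqslant\lambda(\one)\leqslant Ce^s$. So the first bound follows from Corollary \ref{cor-conv}. By taking geometric means with it, we see that it suffices to bound the difference by $C\varepsilon^c$ when $\varepsilon=|y-y'|$ is small.

Let $R$ be large, and suppose that $\varepsilon\leqslant e^{-3R}$. We claim that
\begin{equation}\label{eq-compare}
|G_\Phi(y,s)-G_\Phi(y',s)|\leqslant C\bigl(e^{-cR}+\varepsilon e^{C_1R}\bigr)
\end{equation}
for a constant $C_1\geqslant2$. The lemma follows on choosing $R$ so that $\varepsilon=e^{-2C_1R}$. By the first bound we may assume that $|s|\leqslant R$.

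Let $\cB_y(R)$ be the $\delta$-ball of radius $R$ around $\one$ in $K_y$. On it $|z-\one|\leqslant Ce^R$, and hence $|\ell_y-\ell_{y'}|\leqslant C\varepsilon e^R\leqslant\frac12e^{-R}\leqslant\frac12\ell_y$. By symmetry,
\[
\cB:=\cB_y(R)\cup\cB_{y'}(R)\subset\cB_y(R+1)\cap\cB_{y'}(R+1).
\]
By Corollary \ref{cor-conv}, restricting $x_2,\dots,x_N$ to $\cB$ in Definition \ref{def-g} changes both values of $G_\Phi$ by $O(e^{-cR})$.

Fix $x_1,\dots,x_N\in\cB$, and let $\rho=e^{(d+2)R}$. By Lemma \ref{lem-geom}(a), in each of the two polyhedra we have $\rho\lambda(x_i)\geqslant ce^R$, and $W(x_i,\rho)$ lies in a Euclidean ball $B^*$ of radius $Ce^{(d+3)R}$ around $\one$. Realize the two Poisson processes as restrictions of one process of intensity $e^s$ on $\R^d$. A point of $B^*$ that lies in exactly one of $K_y$ and $K_{y'}$ satisfies $|\ell_y|\leqslant C\varepsilon e^{(d+3)R}$ for some $\ell$. By \eqref{eq-slab}, the two processes agree in $B^*$ except with probability $C\varepsilon e^{CR}$. If they agree there, and the events $\Omega(x_i,\rho)$ occur for both polyhedra, then Lemma \ref{lem-local}(b) shows that every $\chi(X_j,\eta\cup S_J)$ equals $\chi(X_j,(\eta\cap B^*)\cup S_J)$, and so is the same for both. Therefore the two values of $u_A$ differ by at most
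\[
Ce^{CR}\bigl(\varepsilon+\exp(-ce^R)\bigr).
\]
Since $e^s\leqslant e^R$ and $\vol(\cB)\leqslant Ce^{dR}$, integration gives \eqref{eq-compare}.
\end{proof}

\subsection{An alternating sum over faces}
For $I\subseteq\{1,\dots,d\}$ let $y_I$ be obtained from $y$ by setting the coordinates outside $I$ equal to zero. Define
\[
G_{\Phi,I}(y,s)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}G_\Phi(y_{I'},s).
\]
This function depends only on $s$ and the $y_i$ with $i\in I$. By M\"obius inversion $G_\Phi=\sum_IG_{\Phi,I}$.

\begin{lemma}\label{lem-trunc}
As $T\to\infty$ we have $J_\Phi(T)=Q_\Phi(T)+O(e^{-cT})$, where $Q_\Phi$ is the polynomial
\begin{equation}\label{eq-Q}
Q_\Phi(T)=\sum_{I\subsetneq\{1,\dots,d\}}\frac{\prod_{i\in I}w_i}{d!\,(d-1-|I|)!}
\int_{\R_+^I}\int_\R G_{\Phi,I}(e^{-\xi},s)\Bigl(T-s-\sum_{i\in I}w_i\xi_i\Bigr)^{d-1-|I|}ds\,d\xi.
\end{equation}
All the integrals converge absolutely.
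\end{lemma}

\begin{proof}
For $i\in I$, pair each $I'$ not containing $i$ with $I'\cup\{i\}$. Lemma \ref{lem-holder} gives $|G_{\Phi,I}|\leqslant Cy_i^ce^{-c|s|}$. Taking the geometric mean over $i\in I$ we obtain
\begin{equation}\label{eq-GI}
|G_{\Phi,I}(e^{-\xi},s)|\leqslant Ce^{-cH},\qquad H=|s|+\sum_{i\in I}w_i\xi_i.
\end{equation}
This holds for $I=\emptyset$ as well, and it proves the absolute convergence.

We compute the contribution of $G_{\Phi,I}$ to $J_\Phi(T)$. If $I=\{1,\dots,d\}$, then $s=T-\langle w,\xi\rangle$ forces $H\geqslant\max(T,\langle w,\xi\rangle)$, and the contribution is $O(e^{-cT})$. Otherwise the integrand depends on the $\xi_j$ with $j\notin I$ only through $\tau=\sum_{j\notin I}w_j\xi_j$. The image of Lebesgue measure under $\tau$ has density
\[
\frac{\tau^{d-1-|I|}}{(d-1-|I|)!\,\prod_{j\notin I}w_j}\qquad(\tau>0).
\]
Substitute $s=T-\tau-\sum_{i\in I}w_i\xi_i$, and note that $w_1\cdots w_d=d!$. We get the term of \eqref{eq-Q} indexed by $I$, but with the integration restricted to $\tau>0$. On the omitted set we have $H\geqslant T$ and $|\tau|\leqslant H$. By \eqref{eq-GI} the integral over that set is $O(e^{-cT})$.
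\end{proof}

\subsection{Proof of the first theorem}

\begin{theorem}[Polynomiality]\label{th-poly}
Let $Q_{P,\bk}(L)=\sum_\Phi Q_\Phi(L+\log D_\Phi)$. Then
\[
\kappa_\bk(\Pi_t)=Q_{P,\bk}(\log t)+O(t^{-c}),\qquad \kappa_\bk(P_n)=Q_{P,\bk}(\log n)+O(n^{-c}).
\]
\end{theorem}

\begin{proof}
The first formula follows from \eqref{eq-exact} and Lemma \ref{lem-trunc}. As it holds for all $\bk$, every moment of every $f_k(\Pi_n)$, including $k=*$, is bounded by a power of $\log n$.

Let $Z_1,Z_2,\dots$ be independent uniform points of $P$, let $P_j=\conv(Z_1,\dots,Z_j)$, and let $\nu$ be an independent Poisson variable with mean $n$. We may take $\Pi_n=P_\nu$. Since $\Prob(\nu=n)\geqslant cn^{-1/2}$, we get $\E f_k(P_n)^p=O(n)$ for every integer $p\geqslant1$. By H\"older's inequality, every moment of $f_k(P_n)$ is then $O(n^\varepsilon)$ for every $\varepsilon>0$. In particular
\[
\Prob(P_j\neq P_{j-1})=\E f_0(P_j)/j=O(j^{\varepsilon-1}).
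\]
Together with Chebyshev's inequality this gives
\[
\Prob(\Pi_n\neq P_n)\leqslant\Prob(|\nu-n|>n^{2/3})+\sum_{|j-n|\leqslant n^{2/3}}\Prob(P_j\neq P_{j-1})=O(n^{\varepsilon-1/3}).
\]
By the Cauchy-Schwarz inequality the mixed moments in the two models differ by $O(n^{-1/7})$. By \eqref{eq-cumulant} the cumulants differ by $O(n^{-1/8})$.
\end{proof}

\section{The second coefficient}

\subsection{Dependence on the polytope}
Only the sets $I$ with $|I|\leqslant1$ contribute to the first two coefficients of \eqref{eq-Q}. We therefore have to identify $K_y$ for $y$ on a coordinate axis.

\begin{theorem}[Second coefficient]\label{th-second}
The function $\Lambda$ is an affine invariant. There are constants $a_\bk$ and $b_\bk$, independent of $P$, such that the coefficients of $L^{d-1}$ and $L^{d-2}$ in $Q_{P,\bk}(L)$ are
\[
a_\bk\fl(P)\qquad\text{and}\qquad(d-1)a_\bk\Lambda(P)+b_\bk\fl(P).
\]
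\end{theorem}

\begin{proof}
By \eqref{eq-facet} we have $K_0=\R_+^d$. Thus $G_0(s)=G_\Phi(0,s)$ depends neither on $P$ nor on $\Phi$. Let $e_1,\dots,e_d$ be the standard basis, and put
\[
c_0=\int G_0(s)\,ds,\qquad c_1=\int sG_0(s)\,ds,\qquad
B_j=\int_0^1\int\bigl(G_\Phi(qe_j,s)-G_0(s)\bigr)\,ds\,\frac{dq}q.
\]
With $a_\bk=c_0/(d!\,(d-1)!)$, formula \eqref{eq-Q} reads
\begin{equation}\label{eq-top}
Q_\Phi(T)=a_\bk T^{d-1}+\frac{\sum_jw_jB_j-c_1}{d!\,(d-2)!}\,T^{d-2}+\cdots.
\end{equation}

Let $y=qe_j$. By \eqref{eq-facet}, a facet of index $p\neq j-1$ gives the inequality $z_p\geqslant0$. Given $z_j\geqslant0$, the facets of index $j-1$ together give the single inequality
\[
z_{j-1}+q(\beta_j-1)z_j\geqslant0,\qquad
\beta_j=\beta_j(\Phi)=\min\Bigl\{\frac{\ell(o_j)}{\ell(o_{j-1})}:\ell\text{ has index }j-1\Bigr\}.
\]

For $j=1$, the point $o_1$ is the midpoint of the edge $F_1$. So $\beta_1=1/2$, the minimum being attained by a facet through the other end point. Hence $K_{qe_1}=[0,2/q]\times\R_+^{d-1}$, and $B_1$ depends neither on $P$ nor on $\Phi$.

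For $j\geqslant2$, let $F'_{j-1}$ be the other face strictly between $F_{j-2}$ and $F_j$, and let $\Phi'$ be the flag obtained by putting it in place of $F_{j-1}$. Let $h$ and $h'$ be the affine functions on $\aff F_j$ which give, on $F_j$, the distances to $\aff F_{j-1}$ and $\aff F'_{j-1}$. A facet inequality of index $j-1$ restricts on $\aff F_j$ to a positive multiple of $h'+\theta h$ with $\theta\geqslant0$. The value $\theta=0$ occurs, for a facet that contains $F'_{j-1}$ but not $F_j$. Therefore
\begin{equation}\label{eq-beta}
\beta_j(\Phi)=\frac{h'(o_j)}{h'(o_{j-1})}=\frac{h_j(\Phi')}{h_{j-1}(\Phi)\sin\vartheta_j(\Phi)}>0.
\end{equation}
Put $\varrho=1+q(\beta_j-1)>0$. The linear map which replaces $z_{j-1}$ by $(z_{j-1}+q(\beta_j-1)z_j)/\varrho$ sends $K_{qe_j}$ onto $\R_+^d$, fixes $\one$, and has determinant $1/\varrho$. By \eqref{eq-invariance} we get $G_\Phi(qe_j,s)=\varrho^{-1}G_0(s+\log\varrho)$, and so
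\[
B_j=c_0\int_0^1\Bigl(\frac1{1+q(\beta_j-1)}-1\Bigr)\frac{dq}q=-c_0\log\beta_j\qquad(j\geqslant2).
\]

Now put $T=L+\log D_\Phi$ in \eqref{eq-top}, and sum over $\Phi$. The coefficient of $L^{d-1}$ is $a_\bk\fl(P)$. The coefficient of $L^{d-2}$ is a universal multiple of $\fl(P)$ plus $(d-1)a_\bk\Lambda_0(P)$, where
\[
\Lambda_0(P)=\sum_\Phi\Bigl(\log D_\Phi-\sum_{j=2}^dw_j\log\beta_j(\Phi)\Bigr).
\]
Let $H_j=\sum_\Phi\log h_j(\Phi)$ and $\Theta=\sum_\Phi\sum_{j\geqslant2}w_j\log\sin\vartheta_j(\Phi)$. For each $j$ the map $\Phi\mapsto\Phi'$ is an involution, so \eqref{eq-beta} gives
\[
\Lambda_0(P)=\sum_{j=1}^dH_j-\sum_{j=2}^dw_j(H_j-H_{j-1})+\Theta=dH_1+\Theta.
\]
Since $h_1=|F_1|/2$ and $\vol(P)=1$, this equals $\Lambda(P)-d\fl(P)\log2$, which proves the formula for the second coefficient. Finally, $D_\Phi$ and $\beta_j$ are unchanged by volume preserving affine maps, and \eqref{eq-Lambda} is unchanged by dilations. So $\Lambda$ is an affine invariant.
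\end{proof}

\begin{example}[Simple polytopes]\label{ex-simple}
Let $v$ be a vertex of a simple polytope. The flags starting at $v$ correspond to the orderings of the $d$ edges at $v$. For a set $S$ of these edges let $V_S$ be the $|S|$-dimensional volume of the parallelepiped that they span, with $V_\emptyset=1$. If an ordering begins with the $j-2$ edges of $S$, followed by $e$ and $e'$, then
\[
\sin\vartheta_j=\frac{V_S\,V_{S\cup\{e,e'\}}}{V_{S\cup\{e\}}\,V_{S\cup\{e'\}}}.
\]
Let $l_j$ be the mean of $\log V_S$ over the sets with $|S|=j$. If $\vol(P)=1$, the mean of the summands of \eqref{eq-Lambda} over the flags at $v$ is
\[
d\,l_1+\sum_{j=2}^dw_j(l_j-2l_{j-1}+l_{j-2})=l_d=\log\Delta_v.
\]
This proves \eqref{eq-simple}.
\end{example}

\subsection{The expected number of vertices}
By Theorem \ref{th-second} the constants $a_\bk$ and $b_\bk$ can be read off from any one polytope. We use the cube. Together with Theorems \ref{th-poly} and \ref{th-second}, the following gives the third theorem of the introduction.

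\begin{theorem}\label{th-vertices}
For $\bk=(0)$ we have $a_\bk=\dfrac1{(d+1)^{d-1}(d-1)!}$ and $b_\bk=(d-1)\gamma_d\,a_\bk$.
\end{theorem}

\begin{proof}
Let $P=[0,1]^d$, so that $\fl(P)=2^dd!$ and $\Lambda(P)=0$. Put $v(t)=\E\vol(P\setminus\Pi_t)$. By the Mecke formula $\E f_0(\Pi_t)=t\,v(t)$. Differentiating the Poisson probabilities gives
\[
-v'(t)=\int_P\E\bigl[\vol\conv(\eta\cup\{x\})-\vol\conv(\eta)\bigr]\,dx.
\]
The increment in brackets is the sum of $\vol\conv(E\cup\{x\})$ over the $d$-element sets $E\subset\eta$ such that the open side of $\aff E$ containing $x$ misses $\eta$. By the Mecke formula again,
\begin{equation}\label{eq-vprime}
-v'(t)=\frac{t^d}{d!}\int_{P^d}\sum_He^{-t\vol(P\cap H)}\int_{P\cap H}\vol\conv(x_1,\dots,x_d,x)\,dx\,dx_1\cdots dx_d,
\end{equation}
where $H$ runs over the two half-spaces bounded by $\aff(x_1,\dots,x_d)$. For almost all tuples a unique vertex of $P$ lies deepest in $H$. At the cost of a factor $2^d$ we may assume that it is the origin. Then $H=\{x:\langle u,x\rangle\leqslant1\}$ with $u\in(0,\infty)^d$.

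Let $\nu_u$ be $|u|^{-1}$ times surface measure on $P\cap\partial H$, and put
\[
V(u)=\vol(P\cap H),\qquad \phi(u)=\int_{P\cap H}(1-\langle u,x\rangle)\,dx,\qquad
\Gamma(u)=\int xx^{\mathsf T}d\nu_u(x).
\]
Note that $\Gamma$ is the Hessian matrix of $\phi$. Write $\Delta=|\det(x_1,\dots,x_d)|$. The simplex in \eqref{eq-vprime} has volume $\Delta(1-\langle u,x\rangle)/d!$. The Blaschke-Petkantschin formula takes the form $dx_1\cdots dx_d=\Delta\,d\nu_u(x_1)\cdots d\nu_u(x_d)\,du$, and expanding the determinants gives $\int\Delta^2d\nu_u^d=d!\det\Gamma(u)$. Thus
\[
-v'(t)=\frac{2^dt^d}{d!}\int_{(0,\infty)^d}e^{-tV(u)}\phi(u)\det\Gamma(u)\,du.
\]

We divide the domain according to the set $I=\{i:u_i<1\}$. If $|I|=d$, then $V\geqslant1/d!$, and the contribution is exponentially small by \eqref{eq-vprime}. Suppose that $|I|<d$, and let $U=\prod_{i\notin I}u_i$. Denote by $V_I$, $\phi_I$ and $\Gamma_I$ the values obtained by setting $u_i=1$ for all $i\notin I$. For these $i$ the constraint $x_i\leqslant1$ is redundant in $P\cap H$. Rescaling $x_i$ therefore gives
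\[
V=V_I/U,\qquad\phi=\phi_I/U,\qquad\det\Gamma=\det\Gamma_I/U^{d+2}.
\]
Here $1/d!\leqslant V_I\leqslant1$, and $\Psi_I=\phi_I\det\Gamma_I/V_I^{d+2}$ is bounded. After the substitution $\theta=tV_I/U$, the contribution of $I$ to $-t^2v'(t)$ becomes
\begin{equation}\label{eq-region}
\frac{2^d}{d!}\int_{(0,1)^I}\Psi_I\int_0^{tV_I}\theta^{d+1}e^{-\theta}\,\frac{\bigl(\log(tV_I/\theta)\bigr)^{d-1-|I|}}{(d-1-|I|)!}\,d\theta\,\prod_{i\in I}du_i.
\end{equation}
With $L=\log t$, this is $O(L^{d-3})$ when $|I|\geqslant2$.

For $I=\emptyset$ we have $V=1/(d!\,U)$ and $\phi=1/((d+1)!\,U)$. Computing the Hessian gives $\det\Gamma_\emptyset=(d+1)\phi_\emptyset^d$, and hence $\Psi_\emptyset=d!/(d+1)^d$. For $I=\{i\}$ and $u_i=1-q$ we have $V=p_{d-1}(q)/(d!\,U)$ and $\phi=p_d(q)/((d+1)!\,U)$. In this case
\[
\det\Gamma_I=\phi_I^d\,\frac{d\,p_d\,p_d''-(d-1)(p_d')^2}{p_d^2},\qquad\text{so that}\qquad\int_0^1\Psi_I\,dq=E_d\,\Psi_\emptyset.
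\]
Recall that $\int_0^\infty\theta^{d+1}e^{-\theta}\log\theta\,d\theta=(d+1)!\,\bigl(\sum_{j=1}^{d+1}1/j-\gamma\bigr)$. Adding \eqref{eq-region} for the empty set and the $d$ singletons, and using \eqref{eq-gamma}, we find
\[
-t^2v'(t)=\frac{2^dd}{(d+1)^{d-1}}\Bigl(L^{d-1}+(d-1)(\gamma_d-1)L^{d-2}\Bigr)+o(L^{d-2}).
\]
Since $v(t)\to0$, integration from $t$ to $\infty$ gives
\[
\E f_0(\Pi_t)=t\,v(t)=\frac{2^dd}{(d+1)^{d-1}}\Bigl(L^{d-1}+(d-1)\gamma_dL^{d-2}\Bigr)+o(L^{d-2}).
\]
Comparison with Theorem \ref{th-second} completes the proof.
\end{proof}

\begin{thebibliography}{FVW23}

\bibitem[AW91]{AW} F. Affentranger and J. A. Wieacker. \textit{On the convex hull of uniform random points in a simple $d$-polytope.} Discrete Comput. Geom. 6 (1991), 291--305.

\bibitem[Ar81]{Ar} J. Arthur. \textit{The trace formula in invariant form.} Ann. of Math. (2) 114 (1981), 1--74.

\bibitem[AK21]{AK} M. Asgari and K. Kaveh. \textit{On combinatorics of the Arthur trace formula, convex polytopes, and toric varieties.} arXiv:2103.16837.

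\bibitem[BB93]{BB} I. B\'ar\'any and C. Buchta. \textit{Random polytopes in a convex polytope, independence of shape, and concentration of vertices.} Math. Ann. 297 (1993), 467--497.

\bibitem[BL88]{BL} I. B\'ar\'any and D. G. Larman. \textit{Convex bodies, economic cap coverings, random polytopes.} Mathematika 35 (1988), 274--291.

\bibitem[BR10a]{BRa} I. B\'ar\'any and M. Reitzner. \textit{Poisson polytopes.} Ann. Probab. 38 (2010), 1507--1531.

\bibitem[BR10b]{BRb} I. B\'ar\'any and M. Reitzner. \textit{On the variance of random polytopes.} Adv. Math. 225 (2010), 1986--2001.

\bibitem[BY05]{BY} Yu. Baryshnikov and J. E. Yukich. \textit{Gaussian limits for random measures in geometric probability.} Ann. Appl. Probab. 15 (2005), 213--253.

\bibitem[BuR01]{BuR} C. Buchta and M. Reitzner. \textit{The convex hull of random points in a tetrahedron: solution of Blaschke's problem and more general results.} J. Reine Angew. Math. 536 (2001), 1--29.

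\bibitem[CY17]{CY} P. Calka and J. E. Yukich. \textit{Variance asymptotics and scaling limits for random polytopes.} Adv. Math. 304 (2017), 1--55. arXiv:1601.08025.

\bibitem[Ef65]{Ef} B. Efron. \textit{The convex hull of a random set of points.} Biometrika 52 (1965), 331--343.

\bibitem[FVW23]{FVW} D. Faifman, C. Vernicos and C. Walsh. \textit{Volume growth of Funk geometry and the flags of polytopes.} arXiv:2306.09268.

\bibitem[Gro88]{Gro} P. Groeneboom. \textit{Limit theorems for convex hulls.} Probab. Theory Related Fields 79 (1988), 327--368.

\bibitem[Gru96]{Gru} P. M. Gruber. \textit{Expectation of random polytopes.} Manuscripta Math. 91 (1996), 393--419.

\bibitem[GRT22]{GRT} A. Gusakova, M. Reitzner and C. Th\"ale. \textit{Variance expansion and Berry-Esseen bound for the number of vertices of a random polygon in a polygon.} arXiv:2204.11316.

\bibitem[LP18]{LP} G. Last and M. Penrose. \textit{Lectures on the Poisson process.} Cambridge University Press, 2018.

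\bibitem[Re04]{Re04} M. Reitzner. \textit{Stochastical approximation of smooth convex bodies.} Mathematika 51 (2004), 11--29.

\bibitem[Re05]{Re05} M. Reitzner. \textit{The combinatorial structure of random polytopes.} Adv. Math. 191 (2005), 178--208.

\bibitem[RS63]{RS} A. R\'enyi and R. Sulanke. \textit{\"Uber die konvexe H\"ulle von $n$ zuf\"allig gew\"ahlten Punkten.} Z. Wahrscheinlichkeitstheorie verw. Geb. 2 (1963), 75--84.

\end{thebibliography}
\end{document}
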